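\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Cov}{\operatorname{Cov}}

\title{How to Wash Out a Boundary Condition:\\[2mm]
Weak Spatial Mixing for Colorings\\
of All Graphs with $(1+o(1))\Delta$ Colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

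\begin{document}
\maketitle

\begin{abstract}
By the Dobrushin uniqueness theorem, the $q$-state Potts antiferromagnet on a graph of maximum degree $\Delta$ is disordered at all temperatures when $q>2\Delta$. On the regular tree the true threshold is $q=\Delta+1$. We show that, as regards long-range order, the tree is asymptotically the worst case. If $\Delta\le(1-\epsilon)q$ and $q\ge q_0(\epsilon)$, then on every graph, at every temperature including zero, and under every boundary condition, the color of a vertex is uniform up to an error exponentially small in its distance from the boundary. Moreover, every Gibbs measure is invariant under all permutations of the colors. Nothing is assumed about the girth or the growth of the graph. The proof is self-contained. It erases two colors, resamples them twice, and controls the disagreement between the two samples by a counting inequality involving a third. The same inequality shows that a hard-core lattice gas has a unique Gibbs measure as soon as one Gibbs measure puts, on average, at most $1-\epsilon$ particles in each closed neighborhood.
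\end{abstract}

\noindent
{\bf Mathematics Subject Classification (MSC 2020) codes:}
82B20 (Primary); 05C15, 60K35, 82B26 (Secondary).

\tableofcontents

\section{Introduction}

Let $G$ be a finite or countably infinite graph of maximum degree $\Delta$. Assign colors from $[q]=\{1,\ldots,q\}$ to the vertices outside a finite set $\Lambda$, and then color $\Lambda$ uniformly at random, subject to the rule that each of its vertices differs from its neighbors. How large must $q$ be in order that a vertex deep inside $\Lambda$ receive each color with probability close to $1/q$, whatever the graph and whatever the colors outside? With an exponentially small error, this property is known as (single-site) {\em weak spatial mixing}.

The classical answer, $q>2\Delta$, comes from the Dobrushin uniqueness theorem \cite{Dobrushin,Georgii,SalasSokal}; see also \cite{Jerrum}. In the picture developed by de la Rue, Fern\'andez and Sokal \cite{dFS}, recoloring a vertex removes its ``dirt'' and passes a fraction $1/(q-\Delta)$ of it to each neighbor. Their converse theorems show that when such a scheme fails on a finite region, no rearrangement of the cleaning schedule can rescue it. One has to improve the fraction itself. Now $1/(q-\Delta)$ is the {\em largest}\/ probability that a vertex can give to a color, while the {\em average}\/ over the colors is $1/q$. If the average could be used in place of the maximum, the condition would become $q>\Delta$.

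This is the correct condition on the regular tree \cite{BW,Jonasson}, and it is an old question whether the tree is the worst case; see \cite{BW,Sokal}. For the hard-core lattice gas it is \cite{Weitz}, but for general multi-spin systems it need not be \cite{Sly}. For colorings of arbitrary graphs, the contractive couplings of Vigoda \cite{Vigoda} and of Carlson and Vigoda \cite{CV} lower the constant $2$ to $11/6$ and, for large $\Delta$, to $1.809$; see \cite{CFGZZ} for their consequences for decay of influence. More is known for triangle-free graphs \cite{GMP,GKM}, and for trees and graphs of large girth \cite{CLMM}. Very recently, rapid mixing of the Glauber dynamics has been proved on all graphs for $q\ge\Delta+2$ by Mizgerd \cite{Mizgerd}, and with optimal mixing time for $q\ge(1+o(1))\Delta$ by Boban {\em et al.}\/ \cite{Boban}. Those theorems rest on $\ell^2$ estimates, which by themselves control the influence of an entire boundary only when the graph grows slowly.

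Our main result (Theorem~\ref{thm.main}) is that weak spatial mixing holds on {\em every}\/ graph for $q\ge(1+o(1))\Delta$. The constant $1$ is best possible. It follows that in this range no Gibbs measure breaks the color symmetry, and that correlations between colors decay exponentially in every Gibbs measure. We do not reach the exact value $\Delta+1$. Nor do we prove uniqueness of the Gibbs measure, since we do not exclude the coexistence of two color-symmetric ones; see Section~\ref{sec.converse}.

Several ingredients are borrowed. Erasing a color so as to expose a hidden hard-core gas is an idea of Yang \cite{Yang}, also used in \cite{Boban}. Exchanging two samples on a disagreement cluster goes back to van den Berg and Steif \cite{vdB,vdBS}, and our marks are of Edwards--Sokal type \cite{ES}. Weighing a two-colored component against its edges to a third color, and then averaging over that color, is a theme of Mizgerd's spectral three-color inequality \cite{Mizgerd}. Comparing the volume and the surface of a cluster through a large-deviation bound recalls \cite{AKN}. The new element is an inequality in which the third color is used only as a yardstick. It need not obey the same boundary condition as the other two, and only its {\em mean}\/ density matters.

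The paper is arranged as follows. Section~\ref{sec.setup} contains the definitions and the statements. Section~\ref{sec.three} proves the three-color inequality and applies it to the hard-core gas, where the argument is shortest. In Section~\ref{sec.erase} we erase two colors and bound covariances in terms of disagreement clusters. Section~\ref{sec.small} shows that these clusters are small, and Section~\ref{sec.conv} deduces the results on colorings. Section~\ref{sec.converse} discusses sharpness and what remains open.

\section{Basic set-up}\label{sec.setup}

Let $G=(V,E)$ be a simple graph. We write $N(v)$ for the set of neighbors of $v$, and put $N[v]=N(v)\cup\{v\}$ and $N[S]=\bigcup_{v\in S}N[v]$. A number $\epsilon\in(0,1)$ is fixed throughout. The letters $C$ and $c$ denote positive constants that depend only on $\epsilon$ and may change from line to line.

\subsection{Definition of the models}

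{\bf Potts antiferromagnet.} Suppose that all degrees are at most $\Delta<q$, and let $0\le t\le1$. For a finite set $\Lambda\subseteq V$ and an arbitrary $\xi\in[q]^{V\setminus\Lambda}$, let $\mu_\Lambda^\xi$ be the probability measure on configurations $\sigma\in[q]^V$ equal to $\xi$ off $\Lambda$ given by
\begin{equation}
 \mu_\Lambda^\xi(\sigma)\;\propto\;
 \prod_{uv\in E:\ \{u,v\}\cap\Lambda\neq\varnothing}
 \bigl[\,t+(1-t)\,{\bf 1}\{\sigma_u\ne\sigma_v\}\,\bigr].
 \label{eq.potts}
\end{equation}
The case $t=0$ (zero temperature) is that of uniform proper colorings. A {\em Gibbs measure}\/ is a probability measure on $[q]^V$ having the $\mu_\Lambda^\xi$ as its conditional distributions.

\medskip\noindent
{\bf Hard-core gas.} Given activities $\lambda_v\in[0,\infty)$ and a finite set $U\subseteq V$, let $\nu_U$ give each independent set $X\subseteq U$ a probability proportional to $\prod_{v\in X}\lambda_v$. Imposing a boundary condition amounts to deleting from $U$ the neighbors of the occupied vertices outside $U$. Gibbs measures are defined accordingly.

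\subsection{The slack hypothesis}

A boundary condition on a coloring simply forbids certain colors at certain vertices. It is therefore convenient to work on a finite graph with lists $L(v)\subseteq[q]$, and with the uniform measure $\mu_L$ on the proper colorings satisfying $\sigma_v\in L(v)$ for all $v$.

\begin{quote}
{\bf Slack Hypothesis (SH).} The graph $G$ is finite, and $|L(v)|\ge\deg(v)+\epsilon q$ for every vertex $v$.
\end{quote}

\subsection{Main results}

For colors $a\neq b$, let $\theta_{ab}$ be the map on configurations that interchanges $a$ and $b$. An {\em observable on $A$}\/ is a $[0,1]$-valued function of the configuration on the nonempty finite set $A$.

\begin{theorem}[Weak spatial mixing]\label{thm.main}
There exists $q_0=q_0(\epsilon)$ with the following property. Let $q\ge q_0$, let $G$ have maximum degree at most $(1-\epsilon)q$, and let $0\le t\le1$. Then for all $\Lambda$ and $\xi$, all colors $a\ne b$, and every observable $f$ on $A\subseteq\Lambda$,
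\begin{equation}
 \bigl|\mu_\Lambda^\xi(f)-\mu_\Lambda^\xi(f\circ\theta_{ab})\bigr|
 \;\le\; C\,|A|\log(q|A|)\;e^{-c\dist(A,\Lambda^c)} .
 \label{eq.main}
\end{equation}
In particular, for every $v\in\Lambda$ and every color $a$,
\begin{equation}
 \Bigl|\mu_\Lambda^\xi(\sigma_v=a)-\frac1q\Bigr|
 \;\le\; C\log q\;e^{-c\dist(v,\Lambda^c)} .
 \label{eq.wsm}
\end{equation}
\end{theorem}

\begin{corollary}[Absence of long-range order]\label{cor.main}
Under the same hypotheses, every Gibbs measure $\mu$ is invariant under all permutations of the colors, and
\[
 \bigl|\mu(\sigma_u=\sigma_v)-1/q\bigr|\;\le\; C\log q\;e^{-c\dist(u,v)}
 \qquad\text{for all } u\ne v.
\]
\end{corollary}

Both follow from a statement about lists. It says that two colors which are treated alike near $A$ behave alike on $A$, even if the other colors are constrained close to $A$.

\begin{theorem}[Local symmetry of list colorings]\label{thm.list}
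Assume {\rm (SH)} and $q\ge q_0(\epsilon)$. Let $f$ be an observable on $A$, and suppose that every vertex at distance less than $r$ from $A$ has either both or neither of the colors $a,b$ in its list. Then
\[
 \bigl|\mu_L(f)-\mu_L(f\circ\theta_{ab})\bigr|\;\le\; C\,|A|\log(q|A|)\;e^{-cr}.
\]
\end{theorem}

For the hard-core gas the method yields a uniqueness criterion of Dobrushin's form, in which the worst-case influences are replaced by the densities of a single Gibbs measure.

\begin{theorem}[Density criterion]\label{thm.hc}
Let $G$ have maximum degree at most $\Delta$, where $2\le\Delta<\infty$. Suppose that some Gibbs measure $\nu$ of the hard-core gas satisfies
\begin{equation}
 \sum_{u\in N[v]}\nu(u\text{ is occupied})\;\le\;1-\epsilon
 \qquad\text{for all } v\in V.
 \label{eq.density}
\end{equation}
Then for all finite $U,U'\subseteq V$ and every observable $f$ on $A$,
\[
 |\nu_U(f)-\nu_{U'}(f)|\;\le\;C\,|A|\log(\Delta|A|)\;e^{-c\dist(A,\,U\triangle U')}.
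\]
In particular, $\nu$ is the only Gibbs measure.
\end{theorem}

\section{An inequality for three colors}\label{sec.three}

In this section $H$ is a finite graph, whose vertices we call {\em points}, and $\varphi$ is a proper coloring of $H$ with colors $1,2,3$. An {\em $ij$-chain}\/ is a connected component of the subgraph induced by the colors $i$ and $j$. To {\em flip}\/ a chain is to interchange its two colors. For $i\in\{1,2\}$ we put $i'=3-i$.

\subsection{A counting inequality}

A {\em search}\/ reveals the colors of distinct points, one at each step. Each step is declared beforehand to be of one of the following kinds:
\begin{itemize}
\item a {\em start}, which may reveal any point;
\item an {\em $i$-step}\/ ($i=1,2$), which reveals a neighbor of an already revealed point of color $i'$, and therefore has outcome $i$ or $3$.
\end{itemize}
The choice of the next step, and the decision to stop, are functions of $H$ and of the colors revealed so far.

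Let $\cC$ be the set of revealed points of colors $1$ and $2$, and let $\cB$ be the set of revealed points of color $3$. The search is {\em complete}\/ if no start has outcome $3$ and every neighbor of $\cC$ has been revealed. In that case $\cC$ is a union of $12$-chains and $\cB$ is its outer boundary. We write $e(\cC)$ for the number of edges between $\cC$ and $\cB$.

Now let a set $P$ of {\em pinned}\/ points be given. An $i$-step is {\em free}\/ if the $i3$-chain of the point it reveals contains no pinned point and no point revealed earlier. Let $n_i^+$ and $n_i^-$ be the numbers of free $i$-steps with outcomes $i$ and $3$, respectively, and put
\[
 W_i\;=\;n_i^+-n_i^- .
\]

\begin{lemma}[Volume versus boundary]\label{lem.count}
For a complete search with $k$ starts,
\begin{equation}
 |\cC|\;\le\;e(\cC)+|\cC\cap P|+k+W_1+W_2+\Gamma ,
 \label{eq.count}
\end{equation}
where $\Gamma$ is a quantity that changes sign when the colors $1$ and $2$ are interchanged on all the points outside $\cC$.
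\end{lemma}

\begin{proof}
An {\em $i$-block}\/ is a connected component of the subgraph induced by the points outside $\cC$ that have color $i$ or $3$. Call $z\in\cB$ {\em $i$-old}\/ if its $i$-block contains a pinned point, or a point of $\cB$ revealed before $z$. Let $\cB_j$ be the part of $\cB$ revealed in $j$-steps, and let $o_{ij}$ be the number of $i$-old points in $\cB_j$. Define
\[
 \Gamma\;=\;o_{12}+o_{21}-o_{11}-o_{22}.
\]
Interchanging $1$ and $2$ outside $\cC$ gives a proper coloring on which the search runs in the same way. It interchanges the $1$-blocks with the $2$-blocks, hence $o_{1j}$ with $o_{2j}$, and so it changes the sign of $\Gamma$.

Fix $i$. Let $\cC_i$ be the part of $\cC$ of color $i$, let $e_i$ be the number of edges between $\cC_i$ and $\cB$, and let $k_i$ be the number of starts with outcome $i$. We estimate in two ways the number $F_i$ of $i3$-chains that meet $\cC\cup\cB$ and contain no pinned point.

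The $i3$-chains meeting $\cC\cup\cB$ are assembled from the points of $\cC_i$ and the $i$-blocks meeting $\cB$ by inserting $e_i$ edges. Each inserted edge lowers the number of unpinned components by at most one. The number of unpinned $i$-blocks meeting $\cB$ is the number of points of $\cB$ that are not $i$-old. Hence
\begin{equation}
 F_i\;\ge\;|\cC_i\setminus P|+|\cB|-o_{i1}-o_{i2}-e_i .
 \label{eq.Flower}
\end{equation}

On the other hand, consider the first revealed point of a chain counted by $F_i$. It was not revealed in an $i'$-step, for it would then have color $3$ and be adjacent to an earlier point of color $i$. So it was revealed by a start or by a free $i$-step. Furthermore, a point of $\cB_i$ revealed by a free step is not $i$-old, because its $i$-block lies inside its $i3$-chain. Therefore
\begin{equation}
 F_i\;\le\;k_i+n_i^++n_i^-\;=\;k_i+W_i+2n_i^-\;\le\;k_i+W_i+2\bigl(|\cB_i|-o_{ii}\bigr).
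 \label{eq.Fupper}
\end{equation}
Compare \eqref{eq.Flower} with \eqref{eq.Fupper} and sum over $i=1,2$. The terms $2|\cB|$ cancel, leaving \eqref{eq.count}.
\end{proof}

\subsection{Fluctuations of the free steps}

If flips preserve the law of $\varphi$, each free step is a fair coin toss. For colorings, flips will preserve the law only approximately, with an error that grows with the chain. We deal with large chains by pinning a few points at random.

Let $P_0$ be a fixed set of points, let $\omega$ be a nonnegative function on the points, and let $\gamma\ge0$. Write $\omega(Q)=\sum_{z\in Q}\omega(z)$. Declare each point $z$ to be a {\em ghost}\/ with probability $1-e^{-\gamma\omega(z)}$, independently of the other points and of $\varphi$. Let $P$ consist of $P_0$ and the ghosts.

\begin{lemma}[Free steps are nearly fair]\label{lem.mart}
Let $\varphi$ be random. Suppose that flipping a $13$-chain or $23$-chain $Q$ disjoint from $P_0$ never changes the probability of a coloring by more than a factor $e^{\gamma^2\omega(Q)}$. Then for every search, every integer $T\ge1$, every $x>0$ and $i=1,2$,
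\[
 \PP\bigl(\text{the search takes at most $T$ steps and } W_i\ge\gamma T+x\bigr)\;\le\;e^{-x^2/(2T)} .
\]
\end{lemma}

\begin{proof}
Condition on the set of points of color $i'$. This determines the $i3$-chains, each of which has two proper colorings. Let $\cF_j$ be generated by the colors and the ghosts in all the $i3$-chains touched during the first $j$ steps. The choice of step $j+1$ is $\cF_j$-measurable. Its contribution to $W_i$ lies in $\{-1,0,1\}$, is $\cF_{j+1}$-measurable, and vanishes unless the step is an $i$-step into an untouched chain $Q$ disjoint from $P_0$.

In the latter case the conditional probabilities of the two colorings of $Q$ are within a factor $e^{\gamma^2\omega(Q)}$ of each other, so they differ by at most $\gamma^2\omega(Q)$. Independently of this, $Q$ contains no ghost with probability $e^{-\gamma\omega(Q)}$. The conditional mean of the contribution is thus at most $\gamma^2\omega(Q)e^{-\gamma\omega(Q)}\le\gamma$. Set the contributions equal to zero once the search has stopped, and apply the Azuma--Hoeffding inequality to the first $T$ of them.
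\end{proof}

\subsection{Three independent sets as a coloring}\label{sec.triple}

Let $X,Y,Z$ be finite independent sets in a graph whose vertices we call {\em sites}. Let the {\em multiplicity}\/ $m(x)$ be the number of these three sets that contain $x$. Form a graph $H$ by placing $m(x)$ points at each site $x$, and joining two distinct points when their sites are equal or adjacent.

A proper $3$-coloring of $H$ defines a triple of independent sets with multiplicity $m$, the colors $1,2,3$ standing for $X,Y,Z$. Each such triple arises from exactly $\prod_x m(x)!$ colorings. Given $(X,Y,Z)$, we take $\varphi$ to be uniform among them. The $12$-chains correspond to the components of $X\triangle Y$, together with one isolated pair of points at each site of $X\cap Y$. We identify each site of $X\triangle Y$ with its point of color $1$ or $2$.

\subsection{Removing distant sites}

We shall pass from one boundary condition to another by removing sites. Let $n_y$ be the indicator that $y$ is occupied. If a measure $\nu_{U\setminus y}$ is obtained from $\nu_U$ by conditioning on $n_y=0$, then
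\begin{equation}
 \nu_U(f)-\nu_{U\setminus y}(f)\;=\;\frac{\Cov_{\nu_U}(f,n_y)}{1-\nu_U(n_y)} .
 \label{eq.remove}
\end{equation}
For independent samples $X,Y$ of $\nu_U$ we also have
\begin{equation}
 \Cov_{\nu_U}(f,n_y)\;=\;\tfrac12\,\EE\bigl[(f(X)-f(Y))\,(n_y(X)-n_y(Y))\bigr].
 \label{eq.cov}
\end{equation}
Our estimates will bound the sum of \eqref{eq.remove} over $y$ for a {\em fixed}\/ set $U$. This suffices, at the price of a logarithm.

\begin{lemma}\label{lem.remove}
Let $F$ be a real function on the subsets of a finite set $U_0$. Let $D\subseteq U_0$ be a disjoint union of sets $D_j$ $(r\le j\le\infty)$ with $|D_j|\le h\beta^j$, where $h\ge1$ and $\beta\ge2$. Suppose that
\[
 \sum_{y\in D_j\cap U}|F(U)-F(U\setminus y)|\;\le\;C_0\,h\,e^{-2c_0j}
 \qquad\text{for all $U\subseteq U_0$ and all $j$},
\]
where $C_0,c_0>0$. Then $|F(U_0)-F(U_0\setminus D)|\le C_1h\log(\beta h)\,e^{-c_0r}$, with $C_1$ depending only on $C_0$ and $c_0$.
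\end{lemma}

\begin{proof}
Remove the sets $D_j$ in turn. Within $D_j$, always remove a site that changes $F$ least. When $l$ sites of $D_j$ remain, the change is at most $C_0he^{-2c_0j}/l$. Thus $D_\infty$ costs nothing, and for finite $j$ the set $D_j$ costs at most $C_0he^{-2c_0j}(1+\log h+j\log\beta)$. Sum over $j\ge r$.
\end{proof}

\subsection{Application to the hard-core gas}

\begin{proof}[Proof of Theorem~\ref{thm.hc}]
Fix a finite set $U$ and a vertex $x$. Let $X,Y$ be samples of $\nu_U$, and let $Z$ be the restriction to $N[U]$ of a sample of $\nu$, all three independent. Let $\cC(x)$ be the component of $x$ in $X\triangle Y$, taken to be empty if $x\notin X\triangle Y$.

Build $H$ and $\varphi$ as in Section~\ref{sec.triple}, and let $P_0$ be the set of points outside $U$. All of these have color $3$. Given $m$, the coloring $\varphi$ is uniform subject to that constraint, since every admissible triple carries the weight $\prod_{v\in U}\lambda_v^{m(v)}$. So Lemma~\ref{lem.mart} applies with $\gamma=0$.

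Let $n\ge4/\epsilon$. Given $X$ and $Y$ with $|\cC(x)|=n$, hypothesis \eqref{eq.density} says that $e(\cC(x))$ has mean at most $(1-\epsilon)n$. By Markov's inequality it is at most $(1-\epsilon/2)n$ with probability at least $\epsilon/2$. The set $\cC(x)$ is found by a complete search with a single start, at one of the at most three points at $x$. Interchanging $1$ and $2$ outside $\cC(x)$ preserves the law and $e(\cC(x))$, so we may also require $\Gamma\le0$ at the cost of a factor $1/2$. When all this happens, the search takes at most $2n$ steps, and \eqref{eq.count} gives $W_1+W_2\ge\epsilon n/2-1\ge\epsilon n/4$. Therefore
\[
 \frac\epsilon4\;\PP\bigl(|\cC(x)|=n\bigr)\;\le\;6\,e^{-\epsilon^2n/256}.
\]

If the component of $y$ in $X\triangle Y$ misses $A$, then exchanging $X$ and $Y$ on it reverses the sign of the integrand in \eqref{eq.cov}. Hence $|\Cov_{\nu_U}(f,n_y)|\le\frac12\sum_{x\in A}\PP(y\in\cC(x))$. The sum of this over all $y$ at distance $j$ from $A$ is at most $C|A|e^{-cj}$.

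Finally, $\lambda_y\,\nu(N[y]\text{ is empty})=\nu(y\text{ is occupied})$, so \eqref{eq.density} gives $\lambda_y\le1/\epsilon$. The denominator in \eqref{eq.remove} is therefore at least $\epsilon/2$. Lemma~\ref{lem.remove} now compares each of $\nu_U(f)$ and $\nu_{U'}(f)$ with $\nu_{U\cap U'}(f)$. Uniqueness follows because a boundary condition only deletes vertices adjacent to the boundary.
\end{proof}

\section{Erasing two colors}\label{sec.erase}

In this section and the next we assume (SH) and fix two colors $a,b$. We put
\[
 s\;=\;\epsilon q-4 ,
\]
and take $q$ large enough that $s\ge\epsilon q/2$. Note that $|N[v]|\le q$ for every $v$.

\subsection{The hidden gas}

A {\em site}\/ is now an element of $V\times\{+,-\}$, and we say that $(v,\pm)$ lies {\em over}\/ $v$. Two distinct sites are adjacent if they lie over the same vertex, or if they have the same sign and lie over adjacent vertices. A {\em pattern}\/ is an independent set $X$ of sites. For any set $X$ of sites, $\pi X$ denotes the set of vertices beneath it. Let
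\[
 U_0\;=\;\{(v,+):a\in L(v)\}\cup\{(v,-):b\in L(v)\}.
\]
Let $\tau$ be a proper coloring from the lists $L(v)\setminus\{a,b\}$, and let $X\subseteq U_0$ be a pattern. Repainting $v$ with $a$ when $(v,+)\in X$, and with $b$ when $(v,-)\in X$, gives a proper coloring from the lists $L(v)$. We call it $\tau\oplus X$.

Conversely, fix a total order on $V$, sample $\sigma$ from $\mu_L$, and let $X$ be the pattern formed by its colors $a$ and $b$. To {\em erase}\/ these colors, visit the vertices $v\in\pi X$ in increasing order, and give each a uniformly chosen color of $L(v)\setminus\{a,b\}$ that is not currently on a neighbor. Call the result $\tau$. The number of choices at $v$ was
\begin{equation}
 k_v(\tau,X)\;=\;\Bigl|\,L(v)\setminus\Bigl(\{a,b\}\cup
 \bigl\{\tau_u:\ u\in N(v),\ u\notin\pi X\text{ or }u<v\bigr\}\Bigr)\Bigr| .
 \label{eq.k}
\end{equation}
Every pair $(\tau,X)$ as above can occur, and it comes from exactly one $\sigma$, namely $\tau\oplus X$. So the law of $(\tau,X)$ is proportional to
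\[
 w(\tau,X)\;=\;\prod_{v\in\pi X}k_v(\tau,X)^{-1}.
\]
For $U\subseteq U_0$ define, on patterns $X\subseteq U$,
\[
 \nu_{\tau,U}(X)=\frac{w(\tau,X)}{\Xi_U(\tau)},\qquad
 \Xi_U(\tau)=\sum_{X\subseteq U}w(\tau,X).
\]
Then $\tau$ has law proportional to $\Xi_{U_0}(\tau)$, and given $\tau$ the pattern $X$ has law $\nu_{\tau,U_0}$. The formulae make sense for an arbitrary map $\tau\colon V\to[q]$, and we always have $k_v\ge s$.

\medskip\noindent
{\bf Remark.} The weight $w(\tau,X)$ depends on $X$ only through $\pi X$, so it treats $a$ and $b$ alike. The only asymmetry of the hidden gas lies in the set $U_0$. This is why we never need to know how distant lists affect the law of $\tau$.

\begin{lemma}\label{lem.basic}
\begin{itemize}
\item[(i)] The measure $\nu_{\tau,U}$ is stochastically dominated by the product measure of density $1/s$ on the sites.
\item[(ii)] Changing $\tau$ at one vertex changes $\log\Xi_U(\tau)$ by at most $2q/s^2$.
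\end{itemize}
\end{lemma}

\begin{proof}
Each $k_v(\tau,X)$ is nondecreasing in $X$, so adding a site to $X$ multiplies $w$ by at most $1/s$. Given the other sites, a site is therefore occupied with probability at most $1/s$. This proves (i).

Changing $\tau_u$ changes $k_v$ by at most $1$, and only for $v\in N(u)$. So it multiplies $w(\tau,X)$ by at most $(1+1/s)^{|\pi X\cap N(u)|}$. By (i), the mean of this factor under $\nu_{\tau,U}$ is at most $(1+s^{-2})^{2q}$. The same bound holds for the reverse change.
\end{proof}

\subsection{Two copies and their clusters}\label{sec.clusters}

Fix $U\subseteq U_0$. Sample $\tau$ from its law above and then, given $\tau$, sample $X$ and $Y$ independently from $\nu_{\tau,U}$. Let $O=\pi X\cup\pi Y$ be the set of {\em occupied}\/ vertices.

The hidden gas is not exactly a hard-core gas, so exchanging $X$ and $Y$ on a component of $X\triangle Y$ is not exactly a symmetry. We restore the symmetry by tying a few components together. For $v\in O$ put
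\[
 h_v\;=\;\left(\frac{k_v(\tau,\varnothing)}{k_v(\tau,X)}\right)^{{\bf 1}\{v\in\pi X\}}
 \left(\frac{k_v(\tau,\varnothing)}{k_v(\tau,Y)}\right)^{{\bf 1}\{v\in\pi Y\}} .
\]
This is a symmetric function of the restrictions of $X$ and $Y$ to the sites over $N[v]$, and
\[
 1-\frac{2\,|O\cap N(v)|}{s}\;\le\;h_v\;\le\;1 .
\]
Let $R$ be a large constant, to be chosen in terms of $\epsilon$, and let $q$ be so large that $s>2R$. Call $v\in O$ {\em crowded}\/ if $|O\cap N(v)|>R$. Put $p_v=1$ if $v$ is crowded, and $p_v=2R/s$ otherwise. Given $(\tau,X,Y)$, {\em mark}\/ each $v\in O$ independently with probability $1-(1-p_v)/h_v$, which lies in $[0,p_v]$. Let $M$ be the set of marked vertices; it contains every crowded vertex.

Two sites of $X\triangle Y$ are {\em linked}\/ if they are adjacent, or if both lie over $N[v]$ for some $v\in M$. The classes of the equivalence relation generated by linking are called {\em clusters}. We write $\cC(x)$ for the cluster of $x$, taken to be empty if $x\notin X\triangle Y$.

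\begin{lemma}[Exchange symmetry]\label{lem.exchange}
Exchanging $X$ and $Y$ on any union of clusters preserves $O$, the clusters, and the probability of $(\tau,X,Y,M)$. Consequently, for every observable $f$ on $A$ and every $y\in U$,
\begin{equation}
 \EE\,\bigl|\nu_{\tau,U}(f)-\nu_{\tau,U\setminus y}(f)\bigr|
 \;\le\;\sum_{x\text{ over }A}\PP\bigl(y\in\cC(x)\bigr),
 \label{eq.influence}
\end{equation}
where $f$ is evaluated on $\tau\oplus X$.
\end{lemma}

\begin{proof}
A cluster is a union of components of $X\triangle Y$, so the exchange produces two patterns in $U$. It preserves $X\triangle Y$, the set $O$, the numbers $p_v$, and the numbers $m_v={\bf 1}\{v\in\pi X\}+{\bf 1}\{v\in\pi Y\}$. Given $\tau$, the probability of $(X,Y,M)$ is proportional to
\[
 \prod_{v\in O}k_v(\tau,\varnothing)^{-m_v}\prod_{v\in O\setminus M}(1-p_v)\prod_{v\in M}(h_v-1+p_v).
\]
For $v\in M$, either all or none of the sites of $X\triangle Y$ over $N[v]$ are exchanged, so $h_v$ is unchanged. This proves the first assertion.

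When the cluster of $y$ contains no site over $A$, the exchange on that cluster reverses the sign of the integrand in \eqref{eq.cov}. Since $\nu_{\tau,U}(n_y)\le1/2$, the bound \eqref{eq.influence} follows from \eqref{eq.remove}.
\end{proof}

\subsection{Marks are sparse}

The occupied set $O$ may well percolate. Nevertheless, its connected subsets come near few marks.

\begin{lemma}\label{lem.sparse}
There is an integer $K=K(\epsilon)$ with the following property. For each $\eta\in(0,1)$ one can choose $R$, and then $q_0$, depending only on $\epsilon$ and $\eta$, so that the following holds for all $q\ge q_0$, all $v_0\in V$ and all integers $\ell\ge1$. With probability at least $1-4e^{-\ell}$, every connected set $S\subseteq O$ with $v_0\in S$ and $|S|\le\ell$ satisfies
\[
 |O\cap N[S]|\le K\ell
 \qquad\text{and}\qquad
 |O\cap N[S\cap M]|\le\eta\ell .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem.basic}(i), $\PP(T\subseteq O)\le(4/s)^{|T|}$ for every $T\subseteq V$. By a {\em plane tree}\/ we mean a subtree of $G$ rooted at $v_0$, together with an ordering of the children of each vertex. There are at most $(4q)^i$ plane trees with $i$ vertices. So the expected number of plane trees in $O$ with at most $\ell$ vertices is at most $B^\ell$, where $B=64/\epsilon$.

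For real numbers $u\ge6j>0$, let $\cA(\ell,j,u)$ be the event that some connected set $S\subseteq O$, with $v_0\in S$ and $|S|\le\ell$, has a subset $J$ with $|J|\le j$ and $|O\cap N[J]|\ge u$. We claim that
\begin{equation}
 \PP\bigl(\cA(\ell,j,u)\bigr)\;\le\;B^{\ell+u+1}\,(6j/u)^{u/2}.
 \label{eq.dominate}
\end{equation}
Indeed, add to $S$ at most $u+1$ vertices of $O\cap N[J]$, so that it contains at least $u$ of them. Join each vertex of $(S\cap N[J])\setminus J$ to one of its neighbors in $J$, and extend this forest to a spanning tree of $S$ rooted at $v_0$. The vertices of $J$ then have $u'\ge u-2j\ge u/2$ children in all. These can be ordered in at least $u'!/j^{u'}\ge(u/6j)^{u/2}$ ways, each of which gives a different plane tree in $O$. Markov's inequality gives \eqref{eq.dominate}.

By \eqref{eq.dominate} we can fix $K$ so that $\PP(\cA(\ell,\ell,K\ell))\le e^{-\ell}$ for all $\ell$. Likewise, for each $\zeta\in(0,1)$ we can fix $\delta(\zeta)\in(0,\zeta/6]$ so that $\PP(\cA(2\ell,\delta(\zeta)\ell,\zeta\ell))\le e^{-\ell}$ for all $\ell$. Put $\delta_1=\delta(\eta)$ and $\delta_2=\delta(\delta_1/4)$, and choose $R\ge4K/\delta_2$. Discard the three events
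\[
 \cA(\ell,\ell,K\ell),\qquad\cA(2\ell,\delta_2\ell,\delta_1\ell/4),\qquad\cA(2\ell,\delta_1\ell,\eta\ell).
\]
Discard also the event that some $S$ as in the statement contains at least $\delta_1\ell/2$ vertices that are marked but not crowded. Its probability is at most $(2B)^\ell(2R/s)^{\delta_1\ell/2}$, which is at most $e^{-\ell}$ when $q$ is large.

Now take any $S$ as in the statement. The first discarded event gives $|O\cap N[S]|\le K\ell$. Suppose that $S$ contained at least $\delta_1\ell/2$ crowded vertices. Form a set $J$ by keeping each vertex of $O\cap N[S]$ independently with probability $1/R$. Each crowded vertex of $S$ has a neighbor in $J$ with probability at least $1-e^{-1}>0.63$. So at least half of them do, with probability greater than $1/4$. On the other hand, $|J|>\delta_2\ell$ with probability at most $K/(R\delta_2)\le1/4$. For some choice of $J$, the set $S\cup J$ would therefore realize the second discarded event.

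Hence $S$ has fewer than $\delta_1\ell/2$ crowded vertices, and so $|S\cap M|\le\delta_1\ell$. The third discarded event gives $|O\cap N[S\cap M]|\le\eta\ell$.
\end{proof}

\section{The clusters are small}\label{sec.small}

We now come to the central estimate.

\begin{proposition}\label{prop.tail}
One can choose $R$ and $q_0$, depending only on $\epsilon$, so that for $q\ge q_0$, every $U\subseteq U_0$ and every site $x$,
\[
 \PP\bigl(|\cC(x)|=n\bigr)\;\le\;Ce^{-cn}\qquad(n\ge1).
\]
\end{proposition}

The probability includes the average over $\tau$. This is essential to our proof, because the third pattern will be extracted from $\tau$ itself.

\subsection{The third copy}

Independently of $(\tau,X,Y,M)$, choose a uniformly random ordered pair $(a',b')$ of distinct colors from $[q]\setminus\{a,b\}$. Put
\begin{align*}
 Z&=\{(v,+):\tau_v=a'\}\cup\{(v,-):\tau_v=b'\},\\
 U'&=\{(v,+):a'\in L(v)\}\cup\{(v,-):b'\in L(v)\}.
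\end{align*}
Erase $a'$ and $b'$ from $\tau$ as before, now using the lists $L(v)\setminus\{a,b,a',b'\}$. Call the result $\tau'$. Let $k'_v(\tau',Z)\ge s$ be the numbers of choices, and let $w'(\tau',Z)=\prod_{v\in\pi Z}k'_v(\tau',Z)^{-1}$. We recover $\tau$ by painting $Z$ onto $\tau'$ with the colors $a',b'$.

Given $(a',b',\tau')$, and with the marks summed out, the law of $(X,Y,Z)$ is therefore proportional to
\begin{equation}
 \Omega(X,Y,Z)\;=\;w(\tau,X)\,w(\tau,Y)\,w'(\tau',Z)\;\frac{\Xi_{U_0}(\tau)}{\Xi_U(\tau)^2}
 \label{eq.Omega}
\end{equation}
on all triples of patterns with $X,Y\subseteq U$ and $Z\subseteq U'$. Here $\tau$ is a function of $Z$.

Construct $m$, $H$ and $\varphi$ from $(X,Y,Z)$ as in Section~\ref{sec.triple}. Let $P_0$ be the set of points at sites outside $U\cap U'$. For a point $z$ over $v$, let $\omega(z)\ge1$ be the number of points over $N[v]$. Define $\gamma>0$ by
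\[
 \gamma^2\;=\;\frac3s+\frac{6q}{s^2},
\]
so that $\gamma\to0$ as $q\to\infty$. Finally, sample the ghosts and let $P$ consist of $P_0$ and the ghosts.

\begin{lemma}[Flips are almost symmetries]\label{lem.flip}
Conditionally on $(a',b',\tau',m)$, the coloring $\varphi$ satisfies the hypothesis of Lemma~\ref{lem.mart}.
\end{lemma}

\begin{proof}
The conditioning determines $H$, $P_0$ and $\omega$, and the conditional probability of a coloring is proportional to \eqref{eq.Omega}. Let $Q$ be a $13$-chain or $23$-chain disjoint from $P_0$. Flipping $Q$ gives another admissible triple. It changes $\pi X$, $\pi Y$, $\pi Z$ and $\tau$ only on the set $V_Q$ of vertices beneath $Q$. By Lemma~\ref{lem.basic}(ii), the logarithm of the last factor in \eqref{eq.Omega} changes by at most $6q|V_Q|/s^2\le6q\,\omega(Q)/s^2$.

The remaining factors form a product $\prod_z k(z)^{-1}$ over all the points. For $z$ over $v$, the number $k(z)$ is $k_v(\tau,X)$, $k_v(\tau,Y)$ or $k'_v(\tau',Z)$, according to the color of $z$. Each of these counts all the $k'_v(\tau',\varnothing)\ge s$ colors of $L(v)\setminus\{a,b,a',b'\}$ that $\tau'$ does not use on $N(v)$. Any further color that it counts is $a'$, $b'$, or the $\tau'$-color of a neighbor of $v$ that carries a point. Hence
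\[
 k'_v(\tau',\varnothing)\;\le\;k(z)\;\le\;k'_v(\tau',\varnothing)+2\omega(z),
\]
both before and after the flip. So the points of $Q$ change the logarithm of the product by at most $2\omega(Q)/s$.

A point $z\notin Q$ over $v$ keeps its color, and by \eqref{eq.k} and its analogue for $k'_v$, the number $k(z)$ changes by at most $|V_Q\cap N(v)|$. The sum of these quantities over $z$ is at most $\omega(Q)$. So these points contribute at most $\omega(Q)/s$. Altogether $\log\Omega$ changes by at most $\gamma^2\omega(Q)$.
\end{proof}

\subsection{Searching a cluster}

A cluster may consist of several $12$-chains, and the marks that link them are not visible to a search. We therefore supply the search with a short list of instructions, and later take a union bound over the instructions.

Fix a site $x$ over $v_0$, and fix orderings of the points and vertices to break all ties. A {\em code}\/ is a pair $(I_1,I_2)$ of finite sets of positive integers. Its search keeps a numbered list of points. To {\em open}\/ a vertex $v$ is to append to the list all the points over $N[v]$ that are not yet in it; this reveals no colors. The search first opens $v_0$. It then repeatedly performs the first available operation among the following, and stops when none is available.
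\begin{itemize}
\item[(a)] Reveal an unrevealed neighbor of a revealed point of color $1$ or $2$.
\item[(b)] Open an unopened vertex lying beneath a revealed point of color $1$ or $2$, or beneath a listed point whose number belongs to $I_2$.
\item[(c)] Start at an unrevealed listed point whose number belongs to $I_1$.
\end{itemize}

Suppose that $\cC(x)\neq\varnothing$, and put
\[
 J=M\cap N[\pi\cC(x)],\qquad S=\pi\cC(x)\cup J .
\]
Call a site of $\cC(x)$ {\em exposed}\/ if it lies over $N[J]$. Let $n_*$ be the number of points over $N[S]$.

\begin{lemma}\label{lem.code}
There is a code with $I_1,I_2\subseteq\{1,\ldots,n_*\}$ whose search is complete and has $\cC=\cC(x)$. It satisfies $|I_2|\le|J|$, and $|I_1|$ is at most one plus the number of exposed sites. It can be chosen in a way that is unaffected by interchanging the colors $1$ and $2$ outside $\cC(x)$.
\end{lemma}

\begin{proof}
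Let $I_1^*$ consist of $x$ and the exposed sites, regarded as points. Let $I_2^*$ consist of the first point over each vertex of $J$. Run the procedure with ``whose number belongs to $I_j$'' replaced by ``which belongs to $I_j^*$''. Let $I_j$ be the set of numbers that the points of $I_j^*$ receive. The code $(I_1,I_2)$ then reproduces this run.

Every start lies in $\cC(x)$, which is a union of $12$-chains. So the search is complete, $\cC\subseteq\cC(x)$, and only vertices of $S$ are opened. In particular the list has at most $n_*$ entries, and no point of color $1$ or $2$ outside $\cC(x)$ is ever revealed.

It remains to show that all of $\cC(x)$ is revealed. The site $x$ is. Suppose that $y\in\cC(x)$ is revealed and that $y'$ is linked to $y$. If they are adjacent, then $y'$ is revealed by (a). Otherwise both lie over $N[v]$ for some $v\in J$. Opening the vertex beneath $y$ lists the point of $I_2^*$ over $v$, so $v$ is opened. This lists the exposed site $y'$, which is therefore revealed.
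\end{proof}

\subsection{The tail bound}

\begin{proof}[Proof of Proposition~\ref{prop.tail}]
Take $K$ from Lemma~\ref{lem.sparse} and put $K'=12(4K^2+6)/\epsilon$. Choose $\eta\in(0,\epsilon/48]$ so small that
\begin{equation}
 4\eta\,\log\frac{eK'}{2\eta}\;\le\;\frac{\epsilon^2}{8192}.
 \label{eq.eta}
\end{equation}
Choose $R$ by applying Lemma~\ref{lem.sparse} with $\eta/(4K)$ in place of $\eta$. From now on $q$ is large in terms of these constants. It suffices to treat $n\ge1/\eta$.

\medskip\noindent
{\em Step 1: Discarding heavily marked clusters.}\/
Let $\cE$ be the event that
\[
 |\cC(x)|=n,\qquad|O\cap N[S]|\le2K^2n,\qquad|O\cap N[J]|\le\eta n/2 .
\]
If $|\cC(x)|=n$, we can add at most $n-1$ marked vertices to $\pi\cC(x)$ to obtain a connected set $S_0\subseteq O$ that contains $v_0$ and has at most $2n$ vertices. The set $S_1=O\cap N[S_0]$ is connected and contains $S$. Apply Lemma~\ref{lem.sparse} first to $S_0$ with $\ell=2n$, and then to $S_1$ with $\ell=2Kn$. This gives
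\begin{equation}
 \PP\bigl(|\cC(x)|=n\bigr)\;\le\;\PP(\cE)+8e^{-2n}.
 \label{eq.step1}
\end{equation}
On $\cE$ we have $|J|\le\eta n/2$ and $|S|\le2n$, and at most $\eta n$ sites are exposed.

\medskip\noindent
{\em Step 2: Averaging over the colors $a',b'$.}\/
Condition on a realization of $(\tau,X,Y,M)$ in $\cE$, and consider a site $(v,+)\in\cC(x)$. Its neighbors of color $3$ in $H$ lie at the sites $(u,+)$ with $u\in N[v]$ and $\tau_u=a'$, and at $(v,-)$ if $\tau_v=b'$. It belongs to $P_0$ precisely when $a'\notin L(v)$. Its mean contribution to $e(\cC(x))+|\cC(x)\cap P_0|$ is therefore at most
\begin{equation}
 \frac{\deg(v)+2+q-|L(v)|}{q-2}\;\le\;\frac{(1-\epsilon)q+2}{q-2}\;\le\;1-\frac\epsilon2 .
 \label{eq.average}
\end{equation}
The same holds for sites $(v,-)$.

Next we count the ghosts in $\cC(x)$. A site that is not exposed lies over an uncrowded vertex, so the mean of its $\omega$ is at most $2(R+1)+2q/(q-2)\le2R+5$. The mean number of ghosts in $\cC(x)$ is thus at most $\eta n+\gamma(2R+5)n\le\epsilon n/6$. Hence $e(\cC(x))+|\cC(x)\cap P|$ has mean at most $(1-\epsilon/3)n$. Also, $n_*$ has mean at most
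\[
 2\,|O\cap N[S]|+\frac{2\,|N[S]|}{q-2}\;\le\;(4K^2+6)\,n .
\]
Let $\cG$ be the event that
\[
 e(\cC(x))+|\cC(x)\cap P|\;\le\;(1-\epsilon/6)\,n
 \qquad\text{and}\qquad n_*\le K'n .
\]
By Markov's inequality, the first condition holds with conditional probability at least $\epsilon/6$, and the second fails with conditional probability at most $\epsilon/12$. So $\PP(\cE\cap\cG)\ge(\epsilon/12)\,\PP(\cE)$.

\medskip\noindent
{\em Step 3: Removing $\Gamma$.}\/
Run the search provided by Lemma~\ref{lem.code}. Consider the involution that interchanges the colors $1$ and $2$ outside $\cC(x)$, leaving $\tau,M,a',b',\tau'$ and the ghosts as they are. It does not change $m$, so by Lemma~\ref{lem.exchange} it preserves the joint law of all our variables. It preserves $\cE$, $\cG$ and the code, and it changes the sign of $\Gamma$. Therefore
\begin{equation}
 \PP\bigl(\cE\cap\cG\cap\{\Gamma\le0\}\bigr)\;\ge\;\frac{\epsilon}{24}\,\PP(\cE).
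 \label{eq.step3}
\end{equation}

\medskip\noindent
{\em Step 4: The union bound.}\/
On the event in \eqref{eq.step3}, the search has at most $\eta n+1\le2\eta n$ starts and at most $n+e(\cC(x))\le2n$ steps. Lemma~\ref{lem.count} gives
\[
 W_1+W_2\;\ge\;\epsilon n/6-2\eta n\;\ge\;\epsilon n/8 .
\]
The code consists of two subsets of $\{1,\ldots,\lfloor K'n\rfloor\}$, each of size at most $2\eta n$. There are at most $(eK'/2\eta)^{4\eta n}$ such codes.

Now condition only on $(a',b',\tau',m)$. Each {\em fixed}\/ code defines a search in the sense of Section~\ref{sec.three}, so Lemmas~\ref{lem.flip} and \ref{lem.mart} apply to it. For large $q$ we have $2\gamma\le\epsilon/32$. The probability that this search takes at most $2n$ steps and has $W_i\ge\epsilon n/16$ is then at most $e^{-\epsilon^2n/4096}$. Summing over $i$ and over the codes, and using \eqref{eq.eta}, we obtain
\[
 \frac{\epsilon}{24}\,\PP(\cE)\;\le\;2\,e^{-\epsilon^2n/8192}.
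\]
Together with \eqref{eq.step1}, this proves the proposition.
\end{proof}

\noindent
{\bf Remark.} The threshold enters through \eqref{eq.average}. Whatever $\tau$ may be, a vertex has a randomly chosen color with probability $1/(q-2)$. This is the average that replaces Dobrushin's maximum.

\section{Convergence to color symmetry}\label{sec.conv}

\begin{proof}[Proof of Theorem~\ref{thm.list}]
For $U\subseteq U_0$ put $F(U)=\EE\,\nu_{\tau,U}(f)$, where the law of $\tau$ is always the one obtained by erasing $a$ and $b$ from $\mu_L$. Thus $F(U_0)=\mu_L(f)$.

Let $D$ be the set of sites $(v,\pm)\in U_0$ such that $(v,\mp)\notin U_0$. Let $D_j$ be the part of $D$ lying over vertices at distance $j$ from $A$. By hypothesis $D_j$ is empty for $j<r$, and clearly $|D_j|\le|A|\,q^j$.

Linked sites lie over vertices at distance at most $2$. So if $x$ lies over $A$ and $\cC(x)$ meets $D_j$, then $|\cC(x)|\ge j/2$. By \eqref{eq.influence} and Proposition~\ref{prop.tail}, for every $U\subseteq U_0$,
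\[
 \sum_{y\in D_j\cap U}|F(U)-F(U\setminus y)|
 \;\le\;\sum_{x\text{ over }A}\EE\Bigl[\,|\cC(x)|\,{\bf 1}\{|\cC(x)|\ge j/2\}\Bigr]
 \;\le\;C|A|\,e^{-cj}.
\]
Lemma~\ref{lem.remove} now gives
\[
 \bigl|\mu_L(f)-\EE\,\nu_{\tau,U_0\setminus D}(f)\bigr|\;\le\;C|A|\log(q|A|)\,e^{-cr}.
\]
The same bound holds for $f\circ\theta_{ab}$. But the set $U_0\setminus D$ and the weight $w(\tau,\cdot)$ are both invariant under reversal of all signs, and this reversal acts on $\tau\oplus X$ as $\theta_{ab}$. Hence $f$ and $f\circ\theta_{ab}$ have the same mean under $\nu_{\tau,U_0\setminus D}$, for every $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Suppose first that $t=0$. For $v\in\Lambda$, let $L(v)$ be the set of colors that $\xi$ does not use on $N(v)\setminus\Lambda$. Then $\mu_\Lambda^\xi$ is the measure $\mu_L$ on the graph induced by $\Lambda$. The size of $L(v)$ exceeds the degree of $v$ in that graph by at least $\epsilon q$, so (SH) holds. All the lists at distance less than $\dist(A,\Lambda^c)-1$ from $A$ equal $[q]$. Theorem~\ref{thm.list} therefore gives \eqref{eq.main}.

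For $t>0$, expand the product in \eqref{eq.potts}. This exhibits $\mu_\Lambda^\xi$ as a mixture of zero-temperature measures on spanning subgraphs of $G$, all with boundary condition $\xi$. Deleting edges neither raises degrees nor shortens distances. So \eqref{eq.main} holds for each term, and hence for the mixture.

Finally, \eqref{eq.wsm} follows on taking $f={\bf 1}\{\sigma_v=a\}$ and averaging over $b$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.main}]
Average \eqref{eq.main} over $\xi$ with respect to $\mu$, and let $\Lambda\uparrow V$. This shows that $\mu$ is invariant under every transposition of colors, hence under every permutation. For the second assertion, apply \eqref{eq.wsm} with $a=\xi_u$ to the balls $\Lambda$ centered at $v$ that do not contain $u$, and again average over $\xi$.
\end{proof}

\section{Converse results}\label{sec.converse}

Two standard examples show that the constant $1$ cannot be improved in either of our criteria.

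\begin{example}[Colorings \cite{BW}]
Let $q\le\Delta$, and consider the rooted tree in which each vertex has $q-1$ children. Its maximum degree is $q$. Color it so that the children of each vertex carry all the $q-1$ other colors. At zero temperature, the colors on any one generation then determine the color of the root. So \eqref{eq.wsm} fails, and the point mass on this coloring is a Gibbs measure that breaks the color symmetry.
\end{example}

\begin{example}[Hard-core gas \cite{Kelly}]
On the $\Delta$-regular tree, $\Delta\ge3$, with constant activity $\lambda=x(1+x)^{\Delta-1}$, there is an automorphism-invariant Gibbs measure of density $x/(1+2x)$. It is the only Gibbs measure if and only if $x\le1/(\Delta-2)$. At the critical value the density is $1/\Delta$. Uniqueness can thus fail with the sum in \eqref{eq.density} arbitrarily close to $1+1/\Delta$.
\end{example}

Our proof needs $q$ to be large because the hidden gas is only approximately a hard-core gas. The results on trees \cite{Jonasson} suggest that this is a limitation of the method.

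\begin{question}
Does \eqref{eq.wsm} hold, with constants depending on $q$, for every $q\ge\Delta+1$?
\end{question}

We have also said nothing about how the boundary condition acts on the erased coloring $\tau$. A color-symmetric quantity, such as the probability that two nearby vertices have the same color, might conceivably remember a distant boundary. By Corollary~\ref{cor.main}, only such quantities could distinguish two Gibbs measures.

\begin{question}
Under the hypotheses of Theorem~\ref{thm.main}, is the Gibbs measure unique?
\end{question}

\end{document}
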